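\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}
\newcommand{\BA}{\mathbb A}\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}
\newcommand{\BH}{\mathbb H}\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}\newcommand{\bK}{\mathbf K}\newcommand{\sB}{\mathscr B}
\newcommand{\CG}{\mathcal G}\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}
\newcommand{\CE}{\mathcal E}\newcommand{\wh}{\widehat}\newcommand{\ov}{\overline}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\Nm}{Nm}
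\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\AS}{AS}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Integral uniformization at arbitrary level]{On the integral $p$-adic uniformization of unitary Shimura curves of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Shimura curve of a group of binary unitary similitudes, and a place $v\mid p$ of the totally real field at which the underlying space is anisotropic. Kudla, Rapoport and Zink uniformize its stable model by the formal Drinfeld half-plane $\wh\Omega$, for levels which are maximal at $v$. We uniformize the stable model, over the integers of $\mathbb C_p$, for an arbitrary level at $v$ and every prime $p$. A semistable model is obtained by normalizing an explicit blow-up of $\wh\Omega$. Its centres are quadratic points and, if $p=2$, also the roots of certain quartics $Q(Z)^2-cZ$. For each level we determine the dual graph, the thickness of the double points, and the components which survive in the stable model.
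\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{History of uniformization}
By a theorem of Cherednik \cite{Ch}, a quaternionic Shimura curve is uniformized by the half-plane $\Omega$ at each place $v$ where the quaternion algebra ramifies and the level is maximal. Over $\BQ$, Drinfeld \cite{Dr} proved an integral form of this theorem. He also constructed the \'etale coverings of $\Omega$ which uniformize the \emph{generic} fiber at deeper level. Boutot--Zink \cite{BZ} and Varshavsky \cite{Va} extended the latter result to totally real fields.

Kudla, Rapoport and Zink \cite{KRZ} treat the curves attached to unitary similitude groups, assuming $p\ne2$ if $v$ ramifies in the CM-field. Their main theorem identifies a moduli scheme with the stable model and uniformizes it by $\wh\Omega$. They also allow deeper level at the other places over $p$, and Rapoport and Wang \cite{RW} obtain an optimal result of this kind for a variant of these curves. Shen and Wu \cite{ShW} prove basic uniformization for canonical integral models of abelian type. In all these integral theorems the level at $v$ contains a parahoric subgroup. For the next level, the first and tame Drinfeld covering, a semistable model is due to Teitelbaum \cite{Te}, comp.\ \cite{Pan}.

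The further coverings are wildly ramified along the special fiber. In the present paper we extend the integral uniformization theorem to all of them.

\subsection{Global results}\label{ss:global}
Let $K$ be a CM-field with maximal totally real subfield $F$. Let $V$ be an anti-hermitian $K$-plane which is indefinite at exactly one archimedean place, and $G$ its group of unitary similitudes with multiplier in $\BG_m$. We denote by $\Sh_\bK$ the associated Shimura curves, as in \cite[\S1.2]{KRZ}. Their reflex field $E\subset\ov\BQ$ contains $F$, via the indefinite place. Let $v\mid p$ be a place of $F$ such that $V_v$ is anisotropic. We embed $\ov\BQ$, over $F$, into a completed algebraic closure $C$ of $F_v$.

The group $\mathrm{SU}(V_v)$ is the group $D^1$ of elements of norm one in the quaternion division algebra $D$ over $F_v$. Let $\Pi$ be a prime element of $D$ and put $D^1_m=D^1\cap(1+\Pi^mO_D)$. We consider levels
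\[
\bK=\big(G(\BQ_p)\cap\bK_v\bK_p^v\big)\cdot\bK^p ,
\]
where $\bK_v$ and $\bK^v_p$ are \emph{arbitrary} open compact subgroups of the similitude groups at $v$ and at the other places over $p$. Let $\bK^\star$ be obtained by replacing $\bK_v$ by the maximal compact subgroup. Put $H=\bK_v\cap D^1$, and let $\Sigma_H\to\Omega$ be the connected Drinfeld covering over $C$ of degree $[D^1:H]$ which belongs to $H$.

In \S\ref{s:main} we define, by an explicit list of discs, $\GL_2(F_v)$-equivariant blow-ups $\wh\Omega_m$ of $\wh\Omega$ over $O_C$, with $\wh\Omega_0=\wh\Omega_1=\wh\Omega$. Let $\wh\Sigma_{H,m}$ be the normalization of $\wh\Omega_m$ in $\Sigma_H$.

\begin{theorem}\label{thm:global}
Let $p$ be any prime, let $\bK^p$ be sufficiently small, and let $D^1_m\subset H$. Let $X$ be a connected component of $\Sh_\bK\otimes_EC$ and $X^\star$ its image in $\Sh_{\bK^\star}\otimes_EC$. Then $X^\star\simeq\Gamma\backslash\Omega$ for a torsion-free discrete cocompact subgroup $\Gamma\subset\SL_2(F_v)$ with the following properties.
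\begin{enumerate}
\item[(i)] The normalization in $X$ of the model $\Gamma\backslash\wh\Omega_m$ of $X^\star$ is a semistable curve over $O_C$, with formal completion $\Gamma\backslash\wh\Sigma_{H,m}$. Its dual graph and the thickness of its double points are given by Theorem \ref{thm:models}\,(i).
\item[(ii)] The stable model of $X$ has formal completion $\Gamma\backslash\wh\Sigma_H$, where $\wh\Sigma_H$ is the contraction of $\wh\Sigma_{H,m}$ determined by the explicit criterion of Theorem \ref{thm:tower}\,(iv).
\item[(iii)] If $H=D^1_m$, the model in (i) is already stable. Its components of positive genus are those over the special points of depth less than $m$, and they are given by Table \ref{table}.
\end{enumerate}
\end{theorem}

For $m=0$ this is the uniformization of the stable model in \cite{KRZ}, after base change to $O_C$. In the notation of that paper, the curves $\Gamma\backslash\wh\Omega_m$ are the connected components of $J(\BQ)\backslash[\wh\Omega_m\times G(\BA_f)/\bK^\star]$.

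Two features of the case $m=0$ are not extended here. We give no moduli interpretation of the blow-up. Also, we do not determine the smallest field over which the stable model is defined. A partial result on the Galois action is Proposition \ref{prop:galois}.

\subsection{Local results}
The discs to be blown up are indexed by a depth $n\geq0$. If $n$ is even or $p$ is odd, they are centred at the points of $\Omega$ which are quadratic over $F_v$. If $n$ is odd and $p=2$, they are centred at the translates of the roots of
\[
Q(Z)^2=cZ,\qquad Q\text{ an Eisenstein quadratic},\quad c\in F_v\text{ of valuation }\tfrac{n+3}2 .
\]
The fibers of the tower over these discs, and over the paths leading to them, are coset spaces for explicit subgroups of $D^1$.

Let us put this in perspective. The closest earlier work concerns the Lubin--Tate tower, which has the same limit as the Drinfeld tower \cite{FGL,SW}. For odd $p$, Weinstein \cite{We} found the affinoids of positive genus in this limit, their reductions and their stabilizers. So the first two curves in Table \ref{table} are his, as is the idea of expanding the determinant around a CM point. The affinoids of even depth are constructed for all $p$ by Boyarchenko and Weinstein \cite{BW}. For $p=2$, Imai and Tsushima \cite{IT1,IT2} treat depth one, and they relate the elliptic curve occurring there to primitive Galois representations \cite{IT3}. Our concern is the position of the components over $\Omega$, the resulting metric graph, and the quotient by an arbitrary $H$. We compute the reductions from scratch, because the same computation is needed to locate them.

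We fiber the tower over a punctured perfectoid disc, with the unipotent group as structure group. This fibration comes from the theory of vector bundles on the Fargues--Fontaine curve, cf.\ \cite[Ch.~II]{FS}. It reduces the problem to abelian coverings of discs, and no cohomological input is needed. The quartics arise from an identity for the Artin--Hasse exponential, of the kind used by Dwork and Pulita \cite{Pu}. The threshold $n=3(d-1)$ below is familiar from Kutzko's work \cite{Ku} on exceptional representations.

\subsection{Layout of the paper}
Section \ref{s:main} contains the local statements and section \ref{s:back} the background. In section \ref{s:ball} we find the points of positive genus of the tower, and in section \ref{s:z} their images in $\Omega$. Section \ref{s:finite} passes to finite level, and section \ref{s:app} to Shimura curves.

\subsection{Notation}
In sections \ref{s:main}--\ref{s:finite}, $F$ is a finite extension of $\BQ_p$, with ring of integers $O$, prime element $\pi$ and residue field $\BF_q$.
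\begin{itemize}
\item $D=F_2[\Pi]$, where $F_2\subset C$ is the unramified quadratic extension and $\Pi^2=\pi$. The main involution is $\gamma\mapsto\gamma^\iota$.
\item The valuation $v$ of $C$ and of its tilt $C^\flat$ satisfies $v(\pi)=1$. On $C$ we put $\ord=2v$, and on $D$ we put $\ord=v\circ\Nrd$. Thus $\ord\pi=2$ and $\ord\Pi=1$. We write $F^{\geq\lambda}=\{f\in F\mid\ord f\geq\lambda\}$, and similarly $F^{>\lambda}$.
\item A continuous character $\psi\colon F\to\BQ_p/\BZ_p$ has \emph{exponent} $k$ if it kills $\pi^{k+1}O$ but not $\pi^kO$. Then $\psi(\pi^ks)=\frac1p\Tr_{\BF_q/\BF_p}(\bar\psi\bar s)$ for $s\in O$, with a unique $\bar\psi\in\BF_q^\times$.
\item Points are Berkovich points over $C$. The skeleton $\sB\subset\Omega$ is the Bruhat--Tits tree, and $\eta(z,r)$ is the Gauss point of the disc $\{z'\mid\ord(z'-z)\geq r\}$. Parameters $\lambda$ are rational.
\end{itemize}

\section{Main local statements}\label{s:main}

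\subsection{Special points}
We always write $n=2k-e$ with $e\in\{0,1\}$.

\begin{definition}\label{def:datum}
A \emph{special datum of depth} $n\geq0$ consists of a polynomial $Q=Z^2-aZ+b\in O[Z]$ and a point $z\in C$, together with an element $\beta$ in case (c), as follows.
\begin{enumerate}
\item[(a)] If $n$ is even, $Q$ is irreducible modulo $\pi$ and $Q(z)=0$. We put $\rho=n/2$.
\item[(b)] If $n$ is odd and $p\neq2$, $Q$ is Eisenstein and $Q(z)=0$. We put $\rho=n/2$.
\item[(c)] If $n$ is odd and $p=2$ (the \emph{dyadic} case), $Q$ is Eisenstein, $\beta=r_0+r_1Z$ is an element of order $k+1$ of the field $F[Z]/(Q)$, and $Q(z)^2=cz$ with $c=\Nm\beta$. Let $d=\min(\ord a,\,1+\ord2)$ be the exponent of the different of this field. We put
\begin{equation}\label{rho}
\rho=\max\Big(\frac n3,\ \frac{n+1-d}2\Big).
\end{equation}
\end{enumerate}
\end{definition}

In all cases $\ord z=e$. Put $r(\lambda)=1+\lambda$ if $e=1$. If $e=0$, let $r$ be the function which is affine between consecutive integers, with $r(j)=j$ for even $j$ and $r(j)=j+\frac{q-1}{q+1}$ for odd $j$. The points
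\[
\eta_\lambda=\eta(z,r(\lambda)),\qquad0\leq\lambda\leq\rho,
\]
lie on a path which leaves $\sB$ at a vertex if $e=0$, and at the midpoint of an edge if $e=1$. The $\GL_2(F)$-translates of the end points $\eta_\rho$ are the \emph{special points of depth} $n$.

In cases (a) and (b), every character of exponent $k$ is called \emph{admissible}. In case (c), a character $\psi$ of exponent $k$ is called admissible if
\begin{equation}\label{adm}
\psi(\Nm\mu+r_0m_1-r_1m_0)=0\quad\text{for all }\mu=m_0+m_1Z\in F[Z]/(Q)\text{ with }\ord\mu>\rho+\tfrac12 .
\end{equation}
This condition determines $\psi$ on $F^{>2\rho+1}$. Indeed, for $\ord\mu\geq k$ the arguments fill a subgroup of index two of $\pi^kO/\pi^{k+1}O$, which gives
\begin{equation}\label{psibar}
\bar\psi=\bar b/\bar c,\qquad\text{where }\bar b=b/\pi\bmod\pi,\quad\bar c=c/\pi^{k+1}\bmod\pi .
\end{equation}
For $\ord\mu=j<k$ they represent all nonzero classes in $\pi^jO/\pi^{j+1}O$, so $\psi$ is determined recursively.

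\subsection{The tower over the special points}
Let $\Sigma_\infty$ be the limit of the $\Sigma_H$. It is a pro-\'etale $D^1$-torsor over $\Omega$, and the pairs $(g,\gamma)\in\GL_2(F)\times D^\times$ with $\det g\cdot\Nrd\gamma=1$ act on it. We shall see that the residue field at a point of type 2 is the perfection of the function field of a curve. We call this the \emph{curve of the point}. It is well defined up to Frobenius twist, and Table \ref{table} is to be read in this sense.

\begin{table}[ht]
\begin{tabular}{lll}
datum&curve&genus\\\hline
$n$ even&$y^q-y=x^{q+1}$&$q(q-1)/2$\\
$n$ odd, $p\neq2$&$y^q-y=x^2$&$(q-1)/2$\\
dyadic, $n>3(d-1)$&$y^2+y=x^{q+1}$&$q/2$\\
dyadic, $n<3(d-1)$, $3\nmid n$&$y^2+y=x^3$&$1$\\
dyadic, $n\leq3(d-1)$, $3\mid n$&$\bar c\,(y^2+y)=x^{q+1}(x^q+x+\bar a)$&$q$\\\hline
\end{tabular}
\medskip
\caption{Curves over the special points. Here $\bar a=a/\pi^{(k+1)/3}\bmod\pi$.}\label{table}
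\end{table}

\begin{theorem}\label{thm:tower}
\leavevmode
\begin{enumerate}
\item[(i)] A point of type $2$ of $\sB$ has exactly one preimage in $\Sigma_\infty$.
\item[(ii)] A point of $\Sigma_\infty$ has positive genus if and only if it lies over a special point. Its curve is then given by Table \ref{table}.
\item[(iii)] For a special datum of depth $n>0$ there are a root $\alpha\in D$ of $Q$ and points $\xi_\lambda\in\Sigma_\infty$ over $\eta_\lambda$, for $0<\lambda\leq\rho$, whose images in any $\Sigma_H$ lie on one lift of the path $[\eta_0,\eta_\rho]$. The stabilizer of $\xi_\lambda$ in $D^1$ is
\[
S_\lambda=\{1+\epsilon\in D^1\mid\ord\epsilon\geq\lambda,\ \ord\Trd(\epsilon\alpha)\geq2\lambda+e\}.
\]
\item[(iv)] Let $H\subset D^1$ be an open subgroup. The image of $\xi_\rho$ in $\Sigma_H$ has positive genus if and only if there is an admissible character $\psi$ with
\[
\psi(\Trd(\epsilon\alpha))=0\quad\text{for all }1+\epsilon\in H\cap S_\rho\text{ with }\ord\epsilon>\rho .
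\]
The point of $\Sigma_H$ over a vertex of $\sB$ has positive genus if and only if $HD^1_1\neq D^1$.
\end{enumerate}
\end{theorem}

Every point over a special point of positive depth is a translate $(g,\gamma)\xi_\rho$. For such a translate, (iv) applies with $\gamma^{-1}H\gamma$ in place of $H$.

\subsection{Formal models}
Semistable formal models of a curve correspond to semistable vertex sets \cite[\S4]{BPR}. Let $T_m\subset\Omega$ be the convex hull of $\sB$ and the special points of depth $<m$. We define $\wh\Omega_m$ to be the model with skeleton $T_m$ and the following vertices:
\begin{itemize}
\item the branch points of $T_m$, and the special points of depth $<m$;
\item the translates of the points $\eta_\lambda$ with $\lambda\in\frac12\BZ\cap[0,\rho]$, for the data of odd depth $<m$.
\end{itemize}
The \emph{thickness} of a double point is the modulus of the annulus which specializes to it.

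\begin{theorem}\label{thm:models}
Let $D^1_m\subset H$.
\begin{enumerate}
\item[(i)] The formal scheme $\wh\Sigma_{H,m}$ is semistable, and its dual graph is the preimage of $T_m$. This graph is a tree, and it maps bijectively over $\sB$, where thickness is divided by $[D^1:H]$. Its fiber over $g\eta_\lambda$ is
\[
H\backslash\{\gamma\in D^\times\mid\det g\cdot\Nrd\gamma=1\}/S_\lambda ,
\]
with the natural projections for decreasing $\lambda$. Along the branch of $\gamma$, thickness is divided by $[S_\lambda:S_\lambda\cap\gamma^{-1}H\gamma]$.
\item[(ii)] Let $T_H$ be the convex hull, in this tree, of $\sB$ and the points of positive genus listed in Theorem \ref{thm:tower}\,(iv). Let $\wh\Sigma_H$ be the model whose vertices are the points of $T_H$ of positive genus or of valence $\geq3$. Then $\Gamma\backslash\wh\Sigma_H$ is the stable model of $\Gamma\backslash\Sigma_H$, for every torsion-free discrete cocompact $\Gamma\subset\SL_2(F)$.
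\item[(iii)] If $H=D^1_m$, then $\wh\Sigma_H=\wh\Sigma_{H,m}$. The components over special points of depth $<m$ are given by Table \ref{table}, and all others are rational.
\end{enumerate}
\end{theorem}

The quartics also govern the Galois action on the elliptic components.

\begin{proposition}\label{prop:galois}
Consider a dyadic datum with $n<3(d-1)$ and $3\nmid n$. Let $\CE$ be the curve of $\xi_\rho$, with origin at infinity. The residue line of $\eta_\rho$ is $\CE/\pm1$ up to perfection, and the roots of $Q^2-cZ$ specialize bijectively to $(\CE[3]\setminus0)/\pm1$. The inertia group of $F$ acts on this line through the full group $\Aut(\CE)/\pm1\simeq A_4$, by permuting these roots.
\end{proposition}

\begin{example}
Let $F=\BQ_2$ and $H=D^1_2$, of index $12$. The roots of $(Z^2-2)^2-4Z$ define a special point of depth one, with three preimages. Suppose that $\Gamma\backslash\sB$ has $N$ vertices, and hence $3N/2$ edges. We get one elliptic curve over each vertex and three elliptic tails over the midpoint of each edge. With the $N/2+1$ loops, this gives arithmetic genus $6N+1$. This is the genus of $\Gamma\backslash\Sigma_H$ by the Hurwitz formula, so there are no further tails.
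\end{example}

\section{Background on the Drinfeld tower}\label{s:back}

\subsection{The space at infinite level}
Let $B$ be the Fargues--Fontaine period ring of $F$, viewed as a sheaf on perfectoid spaces over $C^\flat$. Let $\varphi$ be its $q$-Frobenius and $\theta$ the map to the untilt. The groups $\BH=B^{\varphi^2=\pi}$ and $\BG=B^{\varphi=-\pi}$ are perfectoid open unit discs, via
\[
y=\sum_{i\in\BZ}[Y^{q^{-2i}}]\pi^i,\qquad\{W\}=\sum_{i\in\BZ}[W^{q^{-i}}](-\pi)^i .
\]
In these coordinates, addition is given by formal group laws over $\BF_q$. We put $v(y)=v(Y)$ and $v(\{W\})=v(W)$. The algebra $D$ acts on $\BH$, with $\Pi=\varphi$. The alternating pairing $\BH\times\BH\to\BG$,
\begin{equation}\label{wedge}
y\wedge y'=y\varphi(y')-\varphi(y)y'=\sum_{i\in\BZ}(-1)^i\{Y^{q^i}Y'^{\,q^{1-i}}\},
\end{equation}
satisfies $\gamma y\wedge y'=y\wedge\gamma^\iota y'$. Put $\Theta y=(\theta y,\theta\varphi y)$. This map is equivariant for a linear action of $D$ on $C^2$, and $\theta(y\wedge y')=\det(\Theta y,\Theta y')$. We use the following known facts.

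\begin{enumerate}
\item[(A)] The map $\theta\colon\BG\to\BA^1_C$ is the logarithm on the universal cover of a Lubin--Tate group. It is a pro-\'etale torsor under $Ft$, where $t\in\BG(C^\flat)$ has $v(t)=q/(q-1)$. If $x_1$ is a nowhere vanishing section of $\BH$, then $u\mapsto x_1\wedge u$ makes $\BH$ a pro-\'etale torsor over $\BG$ under $Fx_1$. The latter follows from the exact sequence $0\to\mathcal O\to\mathcal O(1/2)\to\mathcal O(1)\to0$ defined by $x_1$; see \cite[\S II.2]{FS}.
\item[(B)] The tilt of $\Sigma_\infty$ is $\{(x_1,x_2)\in\BH^2\mid x_1\wedge x_2=t\}$, with the obvious group actions. The projection $z$ to $\Omega$ is given by $\Theta x_2=z\,\Theta x_1$. See \cite[\S2]{We} and \cite[\S\S6.4, 6.5, 7.2]{SW}.
\end{enumerate}

Tilting preserves points and residue fields, so we identify $\Sigma_\infty$ with its tilt. By (A), the map $x_1\colon\Sigma_\infty\to\BH\setminus0$ is a torsor $\CG$ under $F$, which acts by $x_2\mapsto x_2+fx_1$. The push-out of an $F$-torsor by a character $\psi$ is denoted by a subscript $\psi$.

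Put $\|(s_0,s_1)\|=\min(\ord s_0,\ord s_1-1)$. Then
\begin{equation}\label{norm}
\|\Theta y\|=\min_{j\in\BZ}\big(2q^{-j}v(y)+j\big).
\end{equation}
Indeed, the even $j$ account for the terms of $\theta y$ and the odd $j$ for those of $\theta\varphi y$, and the minimum is attained at most once in each parity.

We call a point of $\Sigma_\infty$ \emph{standard} if $0\leq\ord z\leq1$ and, in case $\ord z=0$, the residue class of $z$ is not in $\BF_q$. Every point has a standard translate.

\begin{lemma}\label{lem:standard}
At a standard point, $v(x_1)\leq v(x_2)\leq qv(x_1)$. Equality holds on the left exactly if $\ord z=0$, and on the right exactly if $\ord z=1$. Moreover $qv(x_1)+v(x_2)=q/(q-1)$, and $z$ has the same leading term as $(X_2/X_1)^\sharp$.
\end{lemma}
\begin{proof}
The first assertions follow from \eqref{norm}. If $\ord z=0$, the same formula gives $v(x_2-fx_1)=v(x_1)$ for all $f\in O$, so the class of $X_2/X_1$ is not in $\BF_q$. Hence the dominant terms in \eqref{wedge} never cancel, and $v(t)=qv(x_1)+v(x_2)$. It follows that both $v(x_i)$ lie strictly between $1/(q^2-1)$ and $q^2/(q^2-1)$. In this range $X_i^\sharp$ is the dominant term of $\theta x_i$.
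\end{proof}

\subsection{Leading terms}
Fix a nonzero $x_1\in\BH(C^\flat)$ and compatible rational powers of $X_1$. For $y\in\BH$ and $g\in\BG$ put
\[
\ell_j(y)=j+\frac{q^{-j}v(y)/v(x_1)-1}{q-1},\qquad\ell_j(g)=2j-1+\frac{q^{-j}v(g)/v(x_1)-2}{q-1},
\]
and $\ell=\min_{j\in\BZ}\ell_j$. In both cases $\ell$ is a strictly increasing function of $v$. The minimum is attained for the $j$ with $j\leq\ell(y)\leq j+1$, resp.\ $2j-1\leq\ell(g)\leq2j+1$. We have $\ell(x_1)=0$ and $\ell(\gamma y)=\ord\gamma+\ell(y)$.

The \emph{balls} $\BH^{\geq\lambda}$ and $\BG^{\geq\lambda}$ defined by $\ell\geq\lambda$ are subgroups. Write $\BH^{\geq\lambda}=\{v(Y)\geq sv(X_1)\}$. The \emph{leading term} $\bar y$ on this ball is the residue class of $Y/X_1^s$, and likewise for $\BG$. It is additive. For $\gamma\in\Pi^jO_D$, write $\gamma\equiv[\bar\gamma]\Pi^j$ modulo $\Pi^{j+1}$, with $\bar\gamma\in\BF_{q^2}$. Then $\ov{\gamma y}=\bar\gamma\bar y^{q^j}$.

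The $i$-th term of \eqref{wedge} has $\ell_j=\ell_{j-i}(y)+\ell_{j+i-1}(y')$. Hence $\wedge$ maps $\BH^{\geq\lambda}\times\BH^{\geq\lambda'}$ to $\BG^{\geq\lambda+\lambda'}$, and
\begin{equation}\label{lead}
\ov{y\wedge y'}=\sum\nolimits_i(-1)^i\,\bar y^{q^i}\bar y'^{\,q^{1-i}}.
\end{equation}
Here $i$ runs over the integers such that $2i-1=j'-j$ for some integers $j,j'$ with $\lambda\in[j,j+1]$ and $\lambda'\in[j',j'+1]$. In particular, for $x_1'\in x_1+\BH^{>0}$ and $u\in\BH^{\geq\lambda}$,
\begin{equation}\label{leadx}
\ov{x_1'\wedge u}=\begin{cases}(-1)^j\big(\bar u^{q^{1-j}}-\bar u^{q^{-j}}\big)&\text{if }\lambda=2j,\\(-1)^{j+1}\bar u^{q^{-j}}&\text{if }2j<\lambda<2j+2.\end{cases}
\end{equation}

\subsection{Abelian coverings of a ball}
Let $U$ be a ball. Its reduction is, up to perfection, the line $\bar U$ with coordinate $\bar y$. Pull-back embeds $H^1(\bar U,\BQ_p/\BZ_p)$ in $H^1(U,\BQ_p/\BZ_p)$, and the same holds for $U\times U$. A class in the image is called \emph{good}, and its preimage is its \emph{reduction}.

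We write $\AS(h)$ for the class of $s^p-s=h$, so that $\AS(h^p)=\AS(h)$. The classes $\AS(\text{const}\cdot\bar y)$ are called \emph{linear}. They are those of Swan conductor $\leq1$. By the Hurwitz formula, a connected abelian \'etale covering of $\bar U$ is therefore rational if and only if all its characters are linear.

\begin{lemma}\label{lem:good}
For a class in $H^1(U,\BQ_p/\BZ_p)$ the following are equivalent: it is good; it is unramified at the Gauss point; it is trivial on every smaller ball around $0$. A class which is trivial at the Gauss point is trivial.
\end{lemma}
\begin{proof}
We may replace $U$ by the ordinary unit disc over $C^\flat$. A good class has the other two properties. A class of order $p$ is $\AS(h)$, where $h$ is a polynomial with exponents prime to $p$. If $h$ is integral, the class is good. Otherwise the residue extension is inseparable at the Gauss point of $U$ and of every slightly smaller disc, so both properties fail.

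In general we use induction on the order. If a class has one of the two properties, then $p$ times the class is good. Since $H^1(\bar U,\BQ_p/\BZ_p)$ is divisible, we may subtract a good class and assume that the order divides $p$. The last assertion follows, since a good class is detected at the generic point of $\bar U$.
\end{proof}

\begin{lemma}\label{lem:torsor}
Let $x'_1\colon U\to x_1+\BH^{>0}$ and $g\colon U\to\BG^{\geq\lambda}$ be morphisms, where $U$ is a product of balls. The solutions $u\in\BH^{\geq\lambda}$ of $x_1'\wedge u=g$ form a torsor under $F^{\geq\lambda}$. If $\lambda=2k$ and $\psi$ has exponent $k$, its push-out is good, with reduction $\AS((-1)^k\bar\psi\bar g)$.
\end{lemma}
\begin{proof}
By (A), there is a solution $u\in\BH$ at any geometric point. If $\ell(u)<\lambda$, then \eqref{leadx} shows that $\ell(u)$ is an even integer and $\bar u\in\BF_q$. Subtracting an element of $Fx_1'$ then increases $\ell(u)$, and finitely many steps give $\ell(u)\geq\lambda$. As $\bar u$ is integral over $\bar g$, the argument also applies at points of higher rank. The second assertion follows from \eqref{leadx} and Hensel's lemma.
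\end{proof}

\section{The tower over a ball}\label{s:ball}

\subsection{The quadratic approximation}\label{ss:quad}
Let $x=(x_1,x_2)$ be a standard $C^\flat$-point. We use $x_1$ to define $\ell$. Call $w\in\BH(C^\flat)$ \emph{reduced} if $w=0$, or $\ell(w)\notin\BZ$, or $\bar w\notin\BF_{q^2}$. By successive subtraction of leading terms we write
\[
x_2=\alpha x_1+w,\qquad\alpha\in D,\quad w\text{ reduced}.
\]
If $x_2$ is reduced we take $\alpha=0$. Otherwise $e=\ord\alpha=\ord z$ is $0$ or $1$, we have $\ell(w)>e$, and $\bar\alpha\notin\BF_q$ if $e=0$. Let $Q=Z^2-aZ+b$ be the reduced characteristic polynomial of $\alpha$.

Introduce coordinates by $x_1'=x_1+y$ and $x_2'=x_2+\alpha^\iota y+u$. The equation $x_1'\wedge x_2'=t$ becomes
\begin{equation}\label{main}
(x_1+y)\wedge u=M(y),\qquad M(y)=N(y)+w\wedge y,\qquad N(y)=y\wedge\alpha y .
\end{equation}
For $\lambda>0$ we thus regard $\CG$ as a torsor over the ball $y\in\BH^{\geq\lambda}$. Let $Y_\lambda$ be its connected component through $x$. By Lemma \ref{lem:good}, $Y_\lambda$ has a single point $\xi_\lambda$ over the Gauss point. The curve of $\xi_\lambda$ is the abelian covering of the $\bar y$-line whose characters are the reductions of the good classes $\CG_\psi$.

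We say that $x$ is \emph{dyadic of depth} $2k-1$ if $p=2$, $\alpha\ne0$, $e=1$ and $\ell(w)=k+\frac12$.

\begin{proposition}\label{prop:quad}
Let $\psi$ have exponent $k$. Put $\lambda_k=\max(k-\frac e2,\,2k-\ell(w))$, where the first entry is omitted if $\alpha=0$. If $\lambda_k\leq0$, then $\CG_\psi$ is trivial on $\BH^{\geq\lambda}$ for all $\lambda>0$. Otherwise it is good on $\BH^{\geq\lambda_k}$, and its reduction has the following properties.
\begin{enumerate}
\item[(i)] It is non-linear exactly if $\alpha\neq0$, $\ell(w)\geq k+\frac e2$ and $(e,p)\neq(1,2)$. In this case $\lambda_k=k-\frac e2$, and the curve of $\xi_{\lambda_k}$ is the first curve of Table \ref{table} if $e=0$, and the second if $e=1$.
\item[(ii)] It is nonzero, unless $x$ is dyadic of depth $2k-1$ and $\bar\psi=\bar\alpha/\bar w^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
The map $M$ sends $\BH^{\geq\lambda_k}$ to $\BG^{\geq2k}$, and smaller balls to $\BG^{>2k}$. By Lemma \ref{lem:torsor} the reduction is $\AS(\pm\bar\psi\bar M)$. The term $N$ contributes only if $\lambda_k=k-\frac e2$. By \eqref{lead} it then gives
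\begin{equation}\label{Nbar}
\bar N=(\bar\alpha^q-\bar\alpha)\,\bar y^{q+1}\quad(e=0),\qquad\bar N=-\bar\alpha\,\bar y^{2q}\quad(e=1).
\end{equation}
The second formula holds for $N\colon\BH^{\geq\lambda}\to\BG^{\geq2\lambda+1}$ with any $\lambda$.

The term $w\wedge y$ contributes only if $\lambda_k=2k-\ell(w)$, and we claim that it then gives a nonzero linear class. If $\ell(w)\notin\BZ$, its leading term is a single monomial. Otherwise it is $\pm(\bar w^{q^i}\bar y^{q^{1-i}}-\bar w^{q^{i+1}}\bar y^{q^{-i}})$ for some $i$. This has the same class as $\pm(\bar w^{q^{i-1}}-\bar w^{q^{i+1}})\bar y^{q^{-i}}$, and the coefficient is nonzero because $\bar w\notin\BF_{q^2}$.

The two contributions can cancel only if $x$ is dyadic of depth $2k-1$. Then $\bar M=\bar\alpha\bar y^{2q}+\bar w\bar y^q$, and (ii) follows.

In the situation of (i), characters of smaller exponent give trivial classes on $\BH^{\geq\lambda_k}$. Those of larger exponent are nontrivial on a smaller ball, hence not good. So the curve is $s^q-s=\pm\bar M$. The contribution of $w$ is $\BF_q$-linear in $\bar y$ and is removed by a translation.
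\end{proof}

\subsection{The points over the Bruhat--Tits tree}

\begin{proposition}\label{prop:tree}
A point of type $2$ of $\sB$ has one preimage in $\Sigma_\infty$. Over a vertex its curve is $X_1X_2^q-X_1^qX_2=1$, on which $D^1$ acts by scalars through $D^1/D^1_1=\mu_{q+1}$. Over the other points it is rational. Every standard point of type $2$ which does not lie over $\sB$ is of the form $\xi_\lambda$, for a standard $C^\flat$-point $x$ and some $\lambda>0$.
\end{proposition}
\begin{proof}
Fix a circle $v(X_1)=\text{const}$ over which there are standard points. By Lemma \ref{lem:standard}, its radius corresponds to a value of $\ord z$. By Lemma \ref{lem:torsor}, applied fiberwise, the standard points over it form a subtorsor of $\CG$. Its group is $O$ if $\ord z=0$, and $\pi O$ otherwise. The leading term of $x_1\wedge x_2=t$ reads $X_1X_2^q-X_1^qX_2=\text{const}$, resp.\ $X_1^qX_2=\text{const}$.

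Hence the leading term of $z$ is transcendental at a point exactly if that of $X_1$ is. So a standard point of type 2 lies over $\sB$ exactly if it lies over the Gauss point of the circle. Otherwise it lies over the Gauss point of a ball inside the circle, and the last assertion follows.

The same equations show that $x_2$ is reduced at the standard points over all but finitely many residue discs of the circle. By Proposition \ref{prop:quad} with $\alpha=0$, a character of exponent $k\geq1$ gives a nontrivial class on each of these discs. It is therefore ramified at the Gauss point. Thus the inertia group there is $\pi O$, and the residue field is generated by the leading terms of $X_1$ and $X_2$, up to perfection. The curve $X_1X_2^q-X_1^qX_2=1$ is irreducible, so the preimage is unique in all cases.
\end{proof}

This last curve is the Hermitian curve, isomorphic to the first curve of Table \ref{table}. Its quotient by the subgroup of index $h$ in $\mu_{q+1}$ is $s^h=z^q-z$, which has positive genus exactly if $h>1$.

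\subsection{The dyadic case}\label{ss:dyadic}
Let $x$ be dyadic of depth $n=2k-1$, and let $\psi$ have exponent $k$. The polynomial $Q$ is Eisenstein, and $\delta=\alpha-\alpha^\iota$ has order $d\geq2$. Define $\rho<n/2$ by \eqref{rho}. For a map $g$ to $\BG$, let $\CL(g)$ be the torsor $x_1\wedge u_0=g$. It is additive in $g$.

\begin{lemma}\label{lem:cubic}
Let $n/3\leq\lambda\leq n/2$. On $\BH^{\geq\lambda}$ we have $\CG_\psi=\CL_\psi(M)+\AS(\bar\psi h)$, with $h$ as follows. If $\lambda=n/3$ and $3\nmid n$, then $h$ is a nonzero multiple of $\bar y^3$. If $\lambda=n/3$ and $3\mid n$, then $h=\bar\alpha\bar y^{2q+1}+\bar\alpha^q\bar y^{q+2}$. If $\lambda>n/3$, then $h=0$, and there is an isomorphism which takes each solution $u\in\BH^{\geq2\lambda+1}$ of \eqref{main} to a solution $u_0\in u+\BH^{>2k}$.
\end{lemma}
\begin{proof}
Since $M$ has values in $\BG^{\geq2\lambda+1}$, the solutions $u,u_0\in\BH^{\geq2\lambda+1}$ of the two equations form torsors under $F^{\geq2\lambda+1}$. They satisfy
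\[
x_1\wedge(u_0-u)=y\wedge u\in\BG^{\geq3\lambda+1}\subset\BG^{\geq2k}.
\]
A pair $(f,f_0)$ changes $u_0-u$ by $(f_0-f)x_1-fy$. Here $\ell(fy)\geq3\lambda+1\geq2k$. One of these inequalities is strict, since $2n/3+1$ is not an even integer. Hence the pairs with $u_0-u\in\BH^{\geq2k}$ form a torsor under the group of $(f,f_0)$ with $f_0-f\in\pi^kO$, and $\ov{u_0-u}$ changes by the class of $(f_0-f)/\pi^k$. By \eqref{leadx}, the difference of the two classes is $\AS(\bar\psi\,\ov{y\wedge u})$, once we know that this leading term in degree $2k$ is a function of $\bar y$. It vanishes if $\lambda>n/3$, which proves the last assertion.

Let $\lambda=n/3$, and let $j$ be the integer nearest to $\lambda$. By \eqref{leadx} and \eqref{Nbar}, we have $\bar u=\bar\alpha^{q^j}\bar y^{2q^{j+1}}$. If $n=3j\pm1$, then $j$ is even and only $i=j/2+1$ occurs in \eqref{lead}. This gives a nonzero multiple of $\bar y^{3q^i}$. If $n=3j$, then $j$ is odd, and the indices are $i=(j+1)/2$ and $i+1$. They give $(\bar\alpha\bar y^{2q+1}+\bar\alpha^q\bar y^{q+2})^{q^i}$.
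\end{proof}

\begin{proposition}\label{prop:dyadic}
The class $\CG_\psi$ is nontrivial on $\BH^{\geq\rho}$. If it is good on $\BH^{\geq\lambda}$ with $\lambda>\rho$, its reduction is linear.

Suppose that it is good on $\BH^{\geq\rho}$. Then its reduction is non-linear. The characters with good class on this ball are those which agree with $0$ or $\psi$ on $F^{>2\rho+1}$. The curve of $\xi_\rho$ is given by Table \ref{table}, with $\bar c=\bar b/\bar\psi$.
\end{proposition}
\begin{proof}
For a class $\chi$ put $\partial\chi=\chi(y+y')-\chi(y)-\chi(y')$. We use the following remark about classes on the line. If $h$ has odd degree $\geq3$, then $\partial h$ has the same degree, so $\partial\AS(h)$ is not of the form $\AS(\text{const}\cdot\bar y\bar y')$. In particular, $\partial\chi=0$ implies that $\chi$ is linear, since restriction to the diagonal gives $2\chi=0$.

We have $\partial M=y\wedge\delta y'$, which lies in $\BG^{\geq2\lambda+d}$ for $y,y'\in\BH^{\geq\lambda}$. For $\lambda>\rho$, Lemma \ref{lem:cubic} therefore gives $\partial\CG_\psi=0$, and the second assertion follows. Now let $\lambda=\rho$. The class $\CL_\psi(y\wedge\delta y')$ vanishes if $n<3(d-1)$. Otherwise $\rho=k-d/2$, and by \eqref{lead} its reduction is
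\[
\partial\AS(\bar\psi\bar\delta\,\bar y^{q+1})\quad(d\text{ even}),\qquad\AS(\nu\,\bar y\bar y')\text{ with }\nu\neq0\quad(d\text{ odd}).
\]
Here $\bar\delta\in\BF_q^\times$ if $d$ is even, and $n=3(d-1)$ forces $d$ to be even. In all cases $\partial\CG_\psi\neq0$. So $\CG_\psi$ is nontrivial on $\BH^{\geq\rho}$, and it has non-linear reduction if it is good.

Suppose that it is good. By Proposition \ref{prop:quad}, a character of exponent $k'\ne k$ is good exactly if $k'-\frac12\leq\rho$, and its class is then nontrivial only in case of equality. By the same proposition, two good characters of exponent $k$ agree on $\pi^kO$. This gives the description of the good characters.

If $\rho\notin\frac12+\BZ$, the curve is therefore the double covering defined by $\CG_\psi$. Up to a linear class, its reduction is $\AS(\bar\psi h)$, plus $\AS(\bar\psi\bar\delta\bar y^{q+1})$ if $n\geq3(d-1)$. These polynomials are sums of monomials $\bar y^{2^i+2^j}$. Translation by $y_0$ adds a linear class, whose coefficient is a nonzero additive polynomial in a root of $y_0$. So a translation removes the linear class. For the last line of the table, substitute $\bar y=x/\bar\alpha^q$ and use $\bar\alpha^{q+1}=\bar b$.

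If $\rho\in\frac12+\BZ$, then $d$ is odd and $n>3(d-1)$. By \eqref{Nbar}, the characters of exponent $\rho+\frac12$ define, up to perfection, a line with coordinate $s$ such that $\bar y=\text{const}\cdot(s^q+s)$. Over this line the reduction of $\CG_\psi$ becomes a class $\chi$ with $2\chi=0$ and
\[
\partial\chi=\AS\big(\nu'(s^q+s)(s'^q+s')\big)=\partial\AS(\nu's^{q+1})+\AS(\text{const}\cdot ss'),\qquad\nu'\neq0 .
\]
By the remark, $\chi-\AS(\nu's^{q+1})$ is linear, and we conclude as before.
\end{proof}

We call $x$ \emph{special of depth} $n=2k-e>0$ if some $\CG_\psi$ of exponent $k$ has non-linear reduction on some ball. This ball is then $\BH^{\geq\rho}$, with $\rho$ as in Definition \ref{def:datum}. We have shown that the standard points of positive genus are the points $\xi_\rho$ with $x$ special, together with the point over the standard vertex.

\section{The projection to the half-plane}\label{s:z}

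\subsection{Paths and stabilizers}

\begin{proposition}\label{prop:path}
Let $x$ be special of depth $n$, put $z=z(x)$, and let $0<\lambda\leq\rho$. Then $Y_\lambda$ is the set of solutions of \eqref{main} with $y\in\BH^{\geq\lambda}$ and $u\in\BH^{\geq2\lambda+e}$. The stabilizer of $\xi_\lambda$ in $D^1$ is $S_\lambda$. The image of $\xi_\lambda$ in $\Omega$ is $\eta(z,r(\lambda))$, and $Y_\lambda$ maps into the corresponding closed disc.
\end{proposition}
\begin{proof}
Since $\ell(w)\geq\lambda+e$, the set in question is a torsor under $F^{\geq2\lambda+e}$. By Propositions \ref{prop:quad} and \ref{prop:dyadic}, every nontrivial character of this group gives a nontrivial class. So the torsor is connected.

An element $\gamma=1+\epsilon\in D^1$ fixes $\xi_\lambda$ exactly if $\gamma x\in Y_\lambda$. As $\Trd\epsilon=-\Nrd\epsilon$, the coordinates of $\gamma x$ are
\begin{equation}\label{gammax}
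y=\epsilon x_1,\qquad u=(\epsilon\alpha-\alpha^\iota\epsilon)x_1+\epsilon w=\Trd(\epsilon\alpha)\,x_1+\Nrd(\epsilon)\,\alpha^\iota x_1+\epsilon w .
\end{equation}
If $\ord\epsilon\geq\lambda$, the last two terms lie in $\BH^{\geq2\lambda+e}$. This gives the stabilizer.

For $x'\in Y_\lambda$ with image $z'$ we have
\begin{equation}\label{zprime}
(z'-z)\,\Theta x_1'=(\alpha^\iota-z)\,\Theta y+\Theta u .
\end{equation}
Let $e=1$. Then $v(x_1)=1/(2q-2)$, so $\|\Theta y\|=\ell(y)+1/(q-1)$ by \eqref{norm}. Thus $\ord(z'-z)\geq1+\lambda$, and $\Theta u$ does not affect the leading term. The leading term of $(\alpha^\iota-z)\Theta y$ is additive in $\bar y$. It is nonzero, because the determinant of this vector with $\Theta y$ is $\theta N(y)$, whose leading term is nonzero by \eqref{Nbar}. Hence $z'-z$ has nonconstant leading term, as required.

Let $e=0$. Since $O_D^\times=O_{F_2}^\times D^1$, we may translate $x$ by $D^1$ and assume that $\alpha\in F_2$. Here $v(x_1)=q/(q^2-1)$. The terms of $\theta y$ have valuations $q^{-2i}v(y)+i$, which gives
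\[
\ord(\theta y/\theta x_1)\geq r(\lambda)\quad\text{on }\BH^{\geq\lambda},
\]
with nonconstant leading term. From $(z-\alpha)\theta x_1=\theta w$ we get
\begin{equation}\label{zalpha}
\ord(z-\alpha)\geq r(\rho).
\end{equation}
So $\alpha^\iota-z$ is a unit, and the first coordinate of \eqref{zprime} gives the assertion.
\end{proof}

\subsection{The logarithm torsor}
Let $x$ be any standard point with $\ord z=1$. Let $\vartheta$ be $\theta|_\BG$ divided by a constant of order $(q+1)/(q-1)$. The terms of the series $\vartheta g$ then have the orders $\ell_j(g)$. So $\ord\vartheta g\geq\ell(g)$. The leading term of $\vartheta$ on $\BG^{\geq\lambda}$ is a monomial, unless $\lambda$ is an odd integer, where it is additive with $q$ zeros.

Let $\CK$ be the torsor $\vartheta\colon\BG\to\BA^1_C$, with $f\in F$ acting by $g\mapsto g-ft$. Its pull-back $\CK(s)$ by a function $s$ is additive in $s$. Let $\psi$ have exponent $k$. As in Lemma \ref{lem:torsor}, $\CK_\psi$ has nonzero linear reduction on the disc $\ord s\geq2k+1$. Where $\ord s>2k+1$, it has the \emph{naive section}, given by the lifts in $\BG^{>2k+1}$.

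Put $\tau=\vartheta(x_1\wedge y)$. Since $z\tau=\vartheta(x_2\wedge y)$, the torsor $\CK(\omega\tau)$ is trivial for $\omega\in F+Fz$. From $\Theta w=(z-\alpha)\Theta x_1$ we get
\begin{equation}\label{Qz}
(z-\alpha^\iota)\Theta w=Q(z)\,\Theta x_1,\qquad z\,\vartheta(w\wedge y)-\vartheta(w\wedge\alpha y)=Q(z)\,\tau .
\end{equation}
Hence the map $u_0\mapsto x_2\wedge u_0-w\wedge\alpha y$ defines isomorphisms
\begin{equation}\label{LK}
\CL(w\wedge y)\simeq\CK(Q(z)\tau),\qquad\CL(M)\simeq\CK\big(z\,\vartheta N(y)+Q(z)\tau\big).
\end{equation}
For $\omega\in C$, let $\langle\omega\rangle\leq\infty$ be the maximum of $\ord$ on $\omega+F+Fz$.

\begin{lemma}\label{lem:linear}
The class $\CK_\psi(\omega\tau)$ is trivial on $\BH^{\geq\lambda}$ if and only if $\lambda+\langle\omega\rangle>2k+1$. Moreover, $\ord Q(z)=\langle z^2\rangle=\ell(w)+1$.
\end{lemma}
\begin{proof}
We may assume that $\ord\omega=\langle\omega\rangle$, and must show that the class is nontrivial for $\lambda=2k+1-\ord\omega$. Its reduction is the pull-back under $\bar\tau$ of a linear class, with coefficient proportional to the leading term of $\omega$. If $\lambda\notin\BZ$, then $\bar\tau$ is a monomial and we are done. If $\lambda\in\BZ$, then $\bar\tau$ is additive with $q$ zeros, so it kills exactly $q$ linear classes. These come from the $q$ leading terms of elements of $F+Fz$ in this degree. By the choice of $\omega$, its leading term is not among them.

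By the proof of Proposition \ref{prop:quad}, $\CL_\psi(w\wedge y)$ is trivial on $\BH^{\geq\lambda}$ exactly if $\lambda+\ell(w)>2k$. So \eqref{LK} gives $\langle z^2\rangle=\ell(w)+1$. Finally, $\ord Q(z)\geq\ell(w)+1$ by \eqref{Qz}.
\end{proof}

\subsection{The quadratic centres}

\begin{proposition}\label{prop:centres}
Let $n>0$, with $n$ even or $p$ odd. If $x$ is special of depth $n$, then $\xi_\rho$ lies over a special point of depth $n$. Conversely, for every special datum $(Q,z)$ of depth $n$ there is a point $x$ over $z$ which is special of depth $n$ and has $Q(\alpha)=0$.
\end{proposition}
\begin{proof}
Let $n$ be even. The first assertion follows from \eqref{zalpha}. For the converse, regard $z\in F_2$ as an element of $D$. The Newton polygon of $\theta\varphi$ shows that there is $y\neq0$ with $\theta\varphi y=0$. Then $y\wedge zy=(z^\iota-z)y\varphi(y)$ is nonzero and killed by $\theta$. So it equals $t/\Nrd\gamma$ for some $\gamma\in D^\times$. The point $x=(\gamma y,\gamma zy)$ lies over $z$ and has $w=0$ and $\alpha=\gamma z\gamma^{-1}$.

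Let $n$ and $p$ be odd. By Lemma \ref{lem:linear}, a special $x$ has $\ord Q(z)\geq k+\frac32$. The difference of the roots of $Q$ has order $1$, so one root $z_0$ satisfies $\ord(z-z_0)\geq k+\frac12=r(\rho)$. Conversely, if $z$ is a root of an Eisenstein quadratic, the same lemma shows that any $x$ over $z$ has $w=0$, and that $\alpha$ is a root of this quadratic.
\end{proof}

\subsection{The quartic centres}\label{ss:quartic}
Let $x$ be dyadic of depth $n=2k-1$, so that $\ord Q(z)=k+\frac32$. Let $\psi$ have exponent $k$. Put
\[
\varepsilon=\frac n2-\rho=\min\Big(\frac n6,\frac{d-1}2\Big),\qquad\text{so that}\quad0<2\varepsilon\leq d-1\leq\ord2,\quad2\varepsilon<k-\tfrac12 .
\]
We write $s\sim s'$ if $\ord(s/s'-1)\geq2\varepsilon$. Then $s^2\sim s'^2$ if and only if $\ord(s/s'-1)\geq\varepsilon$.

We begin with three observations. First, let $\beta=r_0+r_1\alpha$ have order $k+1$, and put $\beta(z)=r_0+r_1z$. We have $\beta(z)^2-\Nrd\beta=r_1\beta(z)Q'(z)-r_1^2Q(z)$, with $\ord Q'(z)=d$ and $\ord r_1\geq k$. Hence
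\begin{equation}\label{betaz}
\beta(z)^2\sim\Nrd\beta .
\end{equation}

Secondly, put $\sigma=\vartheta(w\wedge y)$. Writing $\Theta y$ in the basis $\Theta x_1,\alpha\Theta x_1$, we find
\[
\vartheta N(x_1)\cdot\vartheta N(y)=Q(z)\tau^2-Q'(z)\tau\sigma+\sigma^2 .
\]
The element $\vartheta N(x_1)=-\vartheta(x_1\wedge w)$ has order exactly $k+\frac12$. So for $A=Q(z)/\vartheta N(x_1)$,
\begin{equation}\label{square}
\ord A=1,\qquad\ord\big(\vartheta N(y)-A\tau^2\big)\geq2\ell(y)+1+2\varepsilon .
\end{equation}

The third observation converts squares into linear terms.

\begin{lemma}\label{lem:AH}
There is $\kappa\in C$ of order $2k+1$ such that $\CK_\psi(s^2/\kappa+s)$ is trivial on the open disc $\ord s>2k+1-\varepsilon$. For the character $f\mapsto\psi(uf)$, with $u\in O^\times$, one may take $\kappa/u$.
\end{lemma}
\begin{proof}
By Cartier duality, every $\BZ_2$-linear map from the Tate module of the Lubin--Tate group to $\BZ_2(1)$ comes from a homomorphism to $\wh\BG_m$ over $O_C$. So $\CK_\psi$ is the pull-back of the covering $\log\colon\wh\BG_m\to\BA^1$ under a homothety $s\mapsto hs$. Comparison of the radii of triviality gives $\ord(2/h)=2k+1$. Let $i^2=-1$. The Artin--Hasse series $\mathrm{AH}(T)=\exp(\sum T^{2^j}/2^j)$ has integral coefficients, and
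\[
\log\big(\mathrm{AH}(T)/\mathrm{AH}(iT)\big)=(1-i)T+T^2\qquad(|T|<1).
\]
Put $hs=(1-i)T$ and $\kappa=-2i/h$. The right side is then $h(s+s^2/\kappa)$, and $|T|<1$ means $\ord s>2k+1-\frac12\ord2$. The last assertion is clear.
\end{proof}

For $j\in\{0,1\}$, let $\omega_j$ be any element with $\omega_j^2\sim\kappa Az^j$, and put $s=\omega_j\tau$. On the balls with $\lambda>\rho+\frac{1-j}2$ we have $\ord s>2k+1-\varepsilon$. By \eqref{square}, the function $z^j\vartheta N(y)-s^2/\kappa$ has order $>2k+1$ there. We obtain:
\begin{enumerate}
\item[$(*)_j$] On these balls, $\CK_\psi(z^j\vartheta N(y)+\omega_j\tau)$ has a section which coincides with the naive one at all points with $\ord(\omega_j\tau)>2k+1$.
\end{enumerate}

\begin{proposition}\label{prop:quartic}
Let $p=2$ and let $n$ be odd. If $x$ is special of depth $n$, then $\xi_\rho$ lies over a special point of depth $n$. Conversely, let $(Q,\beta,z)$ be a special datum of depth $n$. Then any $x$ over $z$ is special of depth $n$, and $\alpha$ can be chosen with $Q(\alpha)=0$. The characters of exponent $k$ which are good on $\BH^{\geq\rho}$ are exactly the admissible ones. For one of them, $(*)_1$ holds with $\omega_1=Q(z)$.
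\end{proposition}
\begin{proof}
\emph{Step 1.} Let $x$ be dyadic of depth $n$. The torsor $\CK(\vartheta N(y))$ is trivial. So $(*)_0$ and Lemma \ref{lem:linear} give $\langle\omega_0\rangle\geq k+1+\varepsilon$, whereas $\ord\omega_0=k+1$. By \eqref{betaz} there is therefore $\beta\in F[\alpha]$ of order $k+1$ with
\begin{equation}\label{kappaA}
\kappa A\sim\Nrd\beta .
\end{equation}
By Lemma \ref{lem:cubic}, \eqref{LK} and $(*)_1$, we have $\CG_\psi=\CK_\psi((Q(z)-\omega_1)\tau)$ on all balls with $\lambda>\rho$. By Lemmas \ref{lem:good} and \ref{lem:linear}, $\CG_\psi$ is good on $\BH^{\geq\rho}$ exactly if $\langle Q(z)-\omega_1\rangle\geq k+\frac32+\varepsilon$. This means that
\begin{equation}\label{crit}
\tilde Q(z)^2\sim z\Nrd\beta\quad\text{for some monic quadratic }\tilde Q\in F[Z].
\end{equation}

\emph{Step 2.} Let $x$ be special, so that \eqref{crit} holds for some $\psi$. Then $\ord(\tilde Q-Q)(z)\geq k+2$. Hence $\tilde Q$ is Eisenstein and has the same value of $\min(d,k+1)$ as $Q$, and so the same $\rho$. Moreover, the norm $c$ of $r_0+r_1Z\in F[Z]/(\tilde Q)$ satisfies $c\sim\Nrd\beta$. For $P=\tilde Q^2-cZ$ we thus have $\ord P(z)\geq2k+3+2\varepsilon$. Now
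\begin{equation}\label{taylor}
P(z+h)=P(z)+\Delta^2+2\tilde Q(z)\Delta-ch,\qquad\Delta=\tilde Q'(z)h+h^2 .
\end{equation}
Consider the Gauss valuation of the disc $\ord h\geq1+\rho$. By \eqref{rho}, $\Delta$ has order exactly $n+2-\rho=k+\frac32+\varepsilon$. So $\Delta^2$ has order $2k+3+2\varepsilon$, and $2\tilde Q(z)\Delta$ has larger order. The term $ch$ has order $\geq2k+3+2\varepsilon$, with equality exactly if $\rho=n/3$. After scaling, $P(z+h)$ is therefore integral with nonconstant reduction. So $P$ has a root in the disc, and the first assertion follows from Proposition \ref{prop:path}.

\emph{Step 3.} Let $(Q,\beta,z)$ be given and let $x$ lie over $z$. Since $\ord Q(z)=k+\frac32$ is not an integer, it equals $\langle z^2\rangle$. By Lemma \ref{lem:linear}, $x$ is dyadic of depth $n$, and the characteristic polynomial $Q_\alpha$ of $\alpha$ has $\ord(Q-Q_\alpha)(z)\geq k+2$. Adding $\alpha'\in\Pi^jO_D$ to $\alpha$, with $j\geq k+1$, changes $Q_\alpha(z)$ by
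\[
-\Trd(\alpha')z+\Trd(\alpha^\iota\alpha')+\Nrd\alpha' .
\]
This realizes every element of $F+Fz$ of order $j+1$, up to terms of higher order. By successive approximation we arrange that $Q_\alpha=Q$, without changing $\ell(w)$.

By Step 1 and the last assertion of Lemma \ref{lem:AH}, we can choose $\psi$ such that \eqref{kappaA} holds for the given $\beta$. Then \eqref{crit} holds, so $x$ is special. We may take $\omega_1=Q(z)$ and $\omega_0=\beta(z)$.

\emph{Step 4.} We show that this $\psi$ is admissible. The function $g(y)=N(y)+(r_0x_1+r_1x_2)\wedge y$ is a section of $\CK(\vartheta N(y)+\omega_0\tau)$. After push-out by $\psi$ it agrees with the section in $(*)_0$ at $y=0$, and hence everywhere. Take $y=\mu x_1$, where $\mu=m_0+m_1\alpha$ has order $>\rho+\frac12$. Then $\tau=m_1\vartheta N(x_1)$ has order $>k$, so the section is the naive one at this point. On the other hand, $N(x_1)=t-x_1\wedge w$ and $2\rho>k-\frac12$, so that
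\[
g(y)\equiv(\Nrd\mu+r_0m_1-r_1m_0)\,t\mod\BG^{>2k+1}.
\]
This proves \eqref{adm}. The admissible characters are now those which agree with $\psi$ on $F^{>2\rho+1}$. By Proposition \ref{prop:dyadic}, these are the good characters of exponent $k$.
\end{proof}

Together with \eqref{psibar}, the results so far prove parts (i) and (ii) of Theorem \ref{thm:tower}, and the formula for the stabilizer in (iii).

\section{The coverings of finite level}\label{s:finite}

\subsection{The action on the curves}
Fix a special datum of depth $n>0$, with $x$ and $\alpha$ as in Proposition \ref{prop:centres} or \ref{prop:quartic}. The curve of $\xi_\rho$ is an abelian \'etale covering of the $\bar y$-line, and $F^{\geq2\rho+e}$ maps onto its group of deck transformations. An element $1+\epsilon\in S_\rho$ commutes with this group and induces the translation of $\bar y$ by $\ov{\epsilon x_1}$. This translation is trivial exactly if $\ord\epsilon>\rho$.

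\begin{proposition}\label{prop:action}
An element $\gamma=1+\epsilon\in S_\rho$ with $\ord\epsilon>\rho$ acts on the curve of $\xi_\rho$ as the deck transformation $f=\Trd(\epsilon\alpha)$.
\end{proposition}
\begin{proof}
Let $x'$ be the translate of $\gamma x$ by $-f$. By \eqref{gammax}, its coordinates are
\[
y=\epsilon x_1,\qquad u=\Nrd(\epsilon)\alpha^\iota x_1+\epsilon w-f\epsilon x_1 .
\]
Thus $y\in\BH^{\geq\lambda}$ and $u\in\BH^{\geq2\lambda+e}$ for all $\lambda$ slightly larger than $\rho$. A deck transformation with a fixed point is trivial. It therefore suffices to show that $x$ and $x'$ lie on the same section of $\CG_\psi$ over $\BH^{\geq\lambda}$, for each good $\psi$. This is clear if $\psi$ kills $F^{>2\rho+e}$, which settles the non-dyadic cases.

In the dyadic case it remains to consider the character $\psi$ for which $(*)_1$ holds with $\omega_1=Q(z)$. We identify $\CG_\psi$ with the torsor in $(*)_1$ by Lemma \ref{lem:cubic} and \eqref{LK}. Then $x$ corresponds to $0\in\BG$. Modulo $\BG^{>2k+1}$, the point $x'$ corresponds to
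\begin{multline*}
x_2\wedge u-w\wedge\alpha y=\Nrd(\epsilon)\big(w\wedge\alpha^\iota x_1-aN(x_1)\big)-f\,x_2\wedge\epsilon x_1\\
+\big(\delta\epsilon-a\Nrd(\epsilon)-f\big)x_1\wedge w+w\wedge\epsilon w .
\end{multline*}
Each term lies in $\BG^{>2k+1}$, because $\ord\epsilon>\rho$, $\ord f\geq2\rho+1$, $2\rho+d\geq2k$ and $3\rho\geq2k-1$. So $x'$ lies on the naive section.

It remains to check that $\ord\tau>k-\frac12$ at $y$, for then this section is the one in $(*)_1$. Apply \eqref{zprime} to $\gamma x$, for which $z'=z$, and take the determinant with $\Theta y$. This gives $\ord\vartheta N(y)>3\rho+1\geq2k$. Now \eqref{square} gives $\ord(A\tau^2)>2k$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}\,(iv)]
The vertices were treated after Proposition \ref{prop:tree}. Up to perfection, the curve of the image of $\xi_\rho$ in $\Sigma_H$ is the quotient of the curve of $\xi_\rho$ by $H\cap S_\rho$. We first divide by the elements with $\ord\epsilon>\rho$. By Proposition \ref{prop:action}, this gives the covering of the $\bar y$-line defined by the good characters which kill the corresponding $\Trd(\epsilon\alpha)$. Those with non-linear reduction are the admissible ones among them. If there are none, the quotient is rational.

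Otherwise we divide further by a group which acts on the line faithfully by translations. We obtain an abelian \'etale covering of the quotient line, whose pull-back is the previous covering. Linear classes pull back to linear classes. So one of its characters is non-linear, and its genus is positive.
\end{proof}

For $j\geq1$, the leading term identifies $D^1_j/D^1_{j+1}$ with $\BF_{q^2}$ if $j$ is odd, and with its subgroup of elements of trace zero if $j$ is even. Hence
\begin{equation}\label{surj}
D^1_{2j-e}\longrightarrow\pi^jO/\pi^{j+1}O,\quad1+\epsilon\longmapsto\Trd(\epsilon\alpha),\quad\text{is surjective for }j\geq1 .
\end{equation}
So the image of $\xi_\rho$ in $\Sigma_m:=\Sigma_{D^1_m}$ has genus zero if $m\leq n$. If $m>n$, then $D^1_m$ fixes all $\xi_\lambda$ and acts trivially on the curve of $\xi_\rho$.

\subsection{The skeleton}
The argument for the next lemma goes back to Raynaud \cite{Ra}.

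\begin{lemma}\label{lem:ray}
Let $\Delta\subset\Omega\setminus\sB$ be a closed disc. Each connected component of its preimage in $\Sigma_m$ has exactly one point over the Gauss point of $\Delta$.
\end{lemma}
\begin{proof}
Cyclic \'etale coverings of $\Delta$ of degree prime to $p$ are trivial. So the Galois group of the component lies in the $p$-group $D^1_1/D^1_m$. A proper decomposition group would lie in a normal subgroup of index $p$. We would get a connected \'etale covering of degree $p$ which splits near the Gauss point. Gluing it to a trivial covering would give a nontrivial \'etale covering of $\BP^1$.
\end{proof}

Consequently, a point of $\Sigma_m$ which does not lie over $\sB$ has only one tangent direction that points towards $\sB$. Since $Y_\lambda$ is connected and maps into the disc of $\eta_\lambda$, the path from the image of $\xi_\rho$ towards $\sB$ passes through the images of all $\xi_\lambda$. This completes the proof of Theorem \ref{thm:tower}.

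\begin{proof}[Proof of Theorem \ref{thm:models}]
We use the following facts about a smooth proper curve of genus $\geq2$, cf.\ \cite[\S\S3, 4]{BPR} and \cite[\S5]{ABBR}. A finite connected subgraph which contains all loops and all points of positive genus is a skeleton. Any finite set of its points of type 2 which includes the end points, the branch points and the points of positive genus is a semistable vertex set. The smallest such subgraph and set give the stable model. If one semistable vertex set is the preimage of another under a finite map, then the first model is the normalization of the second. We apply these facts to the quotients by a group $\Gamma$ as in (ii).

By Theorem \ref{thm:tower}\,(i), the preimage of $\sB$ in $\Sigma_m$ is a copy of $\sB$. There are no loops in $\Sigma_m$, since at the point of a loop farthest from $\sB$ two directions would point towards $\sB$. The points of positive genus are those over the special points of depth $<m$. In particular, these special points form a locally finite set. So the preimage of $T_m$ is the convex hull of $\sB$ and the points of positive genus.

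Over $g\eta_\lambda$ this graph has $[D^1:S_\lambda]$ points. If $e=0$, the index depends only on $\lceil\lambda\rceil$, and the points $\eta_j$ with $j\in\BZ$ are themselves special, of depth $2j$. Let $e=1$, and put $i=\lceil\lambda\rceil$ and $j=\lceil\lambda+\frac12\rceil$. Then $S_\lambda$ is the kernel of the homomorphism
\[
D^1_i\longrightarrow\pi^{\lfloor i/2\rfloor+1}O/\pi^jO,\qquad1+\epsilon\longmapsto\Trd(\epsilon\alpha),
\]
which is surjective by \eqref{surj}. As $[D^1:D^1_i]=(q+1)q^{i-1+\lfloor i/2\rfloor}$, we obtain
\[
[D^1:S_\lambda]=(q+1)\,q^{\lceil2\lambda\rceil-1}.
\]
This number jumps exactly at $\lambda\in\frac12\BZ$.

Over an open edge of $T_m$ the fibers thus have constant cardinality, so there are no branch points over it. A point over a vertex of $\wh\Omega_m$ has positive genus, or lies over a branch point, or lies over a point where the index jumps. In the last two cases it has valence $\geq3$. This proves (iii).

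For general $H$, the formal scheme $\wh\Sigma_{H,m}$ is the quotient of $\wh\Sigma_{D^1_m,m}$ by the finite group $H/D^1_m$. It is therefore semistable \cite[Appendice]{Ra}. Its dual graph is the quotient tree, whose fibers are given by Theorem \ref{thm:tower}\,(iii). The indices in (i) are the degrees of the maps between the corresponding annuli, and a finite map of annuli multiplies the modulus by its degree. This proves (i). Finally, $\Gamma\backslash T_H$ is the smallest connected subgraph which contains all loops and all points of positive genus, and (ii) follows.
\end{proof}

\subsection{The Galois action on the elliptic components}
\begin{proof}[Proof of Proposition \ref{prop:galois}]
Here $\rho=n/3\notin\BZ$, so $S_\rho$ acts on $\CE$ through $\{\pm1\}$ by Proposition \ref{prop:action} and \eqref{surj}. This identifies the residue line of $\eta_\rho$. By \eqref{taylor}, the reduction of $P=Q^2-cZ$ on the disc is $h^4+\text{const}\cdot h$, with a nonzero constant. So all four roots lie in the disc, in distinct residue classes. In particular the Galois group fixes $\eta_\rho$.

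We have $\ord Q(z)=k+\frac32$, and the differences of the roots have order $1+n/3$. So the ramification index of the splitting field is divisible by $12$. The inertia group has a normal Sylow $2$-subgroup, and hence permutes the roots through $A_4$.

An element $\sigma$ of the inertia group multiplies $t$ by a unit of $O$. Composing $\sigma$ with a suitable element of $O_D^\times$, we get a semilinear automorphism of $\Sigma_\infty$ over $\sigma$ which fixes $\xi_\rho$. It induces an automorphism of $\CE$. Thus $A_4$ embeds in $\Aut(\CE)/\pm1$, which is the group of order $12$ of affine maps of the $x$-line defined over $\BF_4$. The only orbit of length four of this group is $\BF_4$, the image of $\CE[3]\setminus0$.
\end{proof}

\section{Application to $p$-adic uniformization}\label{s:app}

\subsection{The generic fiber}
We return to the notation of \S\ref{ss:global}. The derived group of $G$ is the norm-one group $\mathbf B^1$ of a quaternion algebra $\mathbf B$ over $F$, which is split at one archimedean place and has $\mathbf B_v=D$. Let $\bar{\mathbf B}$ be the totally definite algebra which is split at $v$ and agrees with $\mathbf B$ at the other finite places.

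The uniformization theorem for the generic fiber \cite{BZ}, \cite[\S5]{Va} gives isomorphisms
\begin{equation}\label{CD}
\Sh_U(\mathbf B^\times)^{\rm an}_C\simeq\bar{\mathbf B}^\times\backslash\big[\mathcal M_{U_v}\times\mathbf B^\times(\BA^v_{F,f})/U^v\big],
\end{equation}
compatible with changes of the level $U=U_vU^v$. Here $\mathcal M_{U_v}$ is Drinfeld's covering of level $U_v\subset O_D^\times$. Its connected components over $C$ are isomorphic to $\Sigma_{U_v\cap D^1}$, by isomorphisms which lie over elements of $\GL_2(F_v)$. There is no restriction on $p$.

\begin{lemma}\label{lem:generic}
For $X$ and $X^\star$ as in Theorem \ref{thm:global}, there is a torsion-free discrete cocompact $\Gamma\subset\SL_2(F_v)$ such that $X\to X^\star$ is isomorphic to $\Gamma\backslash\Sigma_H\to\Gamma\backslash\Omega$.
\end{lemma}
\begin{proof}
The rational points of the torus $G/G^{\rm der}$ are discrete in its finite adelic points. So, for small $\bK^p$, the groups $G(\BQ)\cap g\bK^\star g^{-1}$ are torsion-free and contained in $\mathbf B^1$. The curve $X$ is defined over $\ov\BQ$. Its complex fiber is the quotient of the upper half-plane by $\mathbf B^1(F)\cap H'U^{1,v}$, where $H'$ is a $D^\times$-conjugate of $H$ and $U^{1,v}\subset\mathbf B^1(\BA^v_{F,f})$ is open and compact. For $X^\star$ one replaces $H'$ by $D^1$.

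Choose a level $U_0=U_vU_0^v$ for $\mathbf B^\times$ whose norm-one part is $H'U^{1,v}$. By Chevalley's theorem on units, we can define $U^v\subset U_0^v$ by a condition on the reduced norm, in such a way that every global unit in $\Nrd(U^v)$ is the square of a global unit lying in $U_0$. At the levels $U_vU^v$ and $O_D^\times U^v$, the stabilizers of connected components in $\mathbf B^\times$ and $\bar{\mathbf B}^\times$ then consist of elements of norm one, up to central elements which act trivially.

Hence $X\to X^\star$ is a map between connected components of the quaternionic curves at these two levels. This holds over $\mathbb C$, and therefore over $\ov\BQ$. Now \eqref{CD} gives the assertion. Up to conjugation, $\Gamma$ is the intersection of $\bar{\mathbf B}^1(F)$ with a conjugate of $U^{1,v}$, and this group is torsion-free for small $\bK^p$.
\end{proof}

\subsection{The integral models}
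\begin{proof}[Proof of Theorem \ref{thm:global}]
The group $\Gamma$ of Lemma \ref{lem:generic} acts freely on $\sB$ and preserves the vertex sets of $\wh\Omega_m$, $\wh\Sigma_{H,m}$ and $\wh\Sigma_H$. The three quotients are proper semistable formal curves over $O_C$, so they are algebraizable. They are models of $X^\star$, $X$ and $X$ respectively. The second is finite over the first, and hence is its normalization in $X$. All assertions now follow from Theorem \ref{thm:models}.
\end{proof}

\begin{thebibliography}{ABBR}
\bibitem[ABBR]{ABBR} O.~Amini, M.~Baker, E.~Brugall\'e, J.~Rabinoff, \emph{Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta}, Res. Math. Sci. \textbf{2} (2015).
\bibitem[BPR]{BPR} M.~Baker, S.~Payne, J.~Rabinoff, \emph{On the structure of non-archimedean analytic curves}, Contemp. Math. \textbf{605} (2013).
\bibitem[BW]{BW} M.~Boyarchenko, J.~Weinstein, \emph{Maximal varieties and the local Langlands correspondence for $GL(n)$}, J. Amer. Math. Soc. \textbf{29} (2016).
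\bibitem[BZ]{BZ} J.-F.~Boutot, Th.~Zink, \emph{The $p$-adic uniformization of Shimura curves}, preprint, Bielefeld 1995; see also arXiv:2212.06886.
\bibitem[Ch]{Ch} I.~V.~Cherednik, \emph{Uniformization of algebraic curves by discrete arithmetic subgroups of $PGL_2(k_w)$ with compact quotient spaces}, Mat. Sb. \textbf{100} (1976).
\bibitem[Dr]{Dr} V.~G.~Drinfeld, \emph{Coverings of $p$-adic symmetric regions}, Funct. Anal. Appl. \textbf{10} (1976).
\bibitem[FGL]{FGL} L.~Fargues, A.~Genestier, V.~Lafforgue, \emph{L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld}, Progr. Math. \textbf{262}, 2008.
\bibitem[FS]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[IT1]{IT1} N.~Imai, T.~Tsushima, \emph{Stable models of Lubin--Tate curves with level three}, arXiv:1111.1893.
\bibitem[IT2]{IT2} N.~Imai, T.~Tsushima, \emph{Affinoids in the Lubin--Tate perfectoid space and simple supercuspidal representations II: wild case}, arXiv:1603.04693.
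\bibitem[IT3]{IT3} N.~Imai, T.~Tsushima, \emph{Geometric realization of the local Langlands correspondence for representations of conductor three}, Publ. Res. Inst. Math. Sci. \textbf{58} (2022).
\bibitem[KRZ]{KRZ} S.~Kudla, M.~Rapoport, Th.~Zink, \emph{On the $p$-adic uniformization of unitary Shimura curves}, arXiv:2007.05211.
\bibitem[Ku]{Ku} P.~Kutzko, \emph{The Langlands conjecture for $Gl_2$ of a local field}, Ann. of Math. \textbf{112} (1980).
\bibitem[Pan]{Pan} L.~Pan, \emph{First covering of Drinfel'd upper half plane and Banach representations of $GL_2(\BQ_p)$}, arXiv:1510.03006.
\bibitem[Pu]{Pu} A.~Pulita, \emph{Rank one solvable $p$-adic differential equations and finite abelian characters via Lubin--Tate groups}, Math. Ann. \textbf{337} (2007).
\bibitem[Ra]{Ra} M.~Raynaud, \emph{$p$-groupes et r\'eduction semi-stable des courbes}, The Grothendieck Festschrift III, Progr. Math. \textbf{88}, 1990.
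\bibitem[RW]{RW} M.~Rapoport, H.~Wang, \emph{On optimal $p$-adic uniformization of unitary Shimura curves}, arXiv:2605.19443.
\bibitem[ShW]{ShW} X.~Shen, P.~Wu, \emph{On $p$-adic uniformization of Shimura varieties}, arXiv:2611.40550.
\bibitem[SW]{SW} P.~Scholze, J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013).
\bibitem[Te]{Te} J.~Teitelbaum, \emph{Geometry of an \'etale covering of the $p$-adic upper half plane}, Ann. Inst. Fourier \textbf{40} (1990).
\bibitem[Va]{Va} Y.~Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. \textbf{49} (1998).
\bibitem[We]{We} J.~Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. \textbf{205} (2016).
\end{thebibliography}

\end{document}
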